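\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\numberwithin{equation}{section}

\title[Symplectic forms on Calabi--Yau manifolds]{Distinguishing symplectic forms on Calabi--Yau manifolds via mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

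\begin{abstract}
A smooth hypersurface of multidegree $(2,2,2,2)$ in $(\CP^1)^4$ is a simply connected Calabi--Yau threefold. We show that it carries infinitely many pairwise non-symplectomorphic symplectic forms, all cohomologous and deformation equivalent to its K\"ahler form. In every odd complex dimension at least five, we find a simply connected projective Calabi--Yau manifold with $b_2=1$ carrying infinitely many deformation types of symplectic forms, all with the same cohomology class, almost complex structure and Gromov--Witten invariants.

The forms are obtained by replacing a copy of $T^2\times D^*S^m$ with the symplectic mapping torus of a power of a Dehn twist. They are distinguished by a rigidity theorem for the Maslov classes of such pieces, which we prove using Lagrangian Floer theory in large finite covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

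\subsection{Statement of results}
The symplectic mapping torus of a symplectomorphism $\phi$ of $M$ is a flat symplectic bundle over the two-torus, with fiber $M$ and monodromy $\phi$. If $\phi$ is smoothly isotopic to the identity, the total space is diffeomorphic to a product, and one can ask whether its symplectic structure remembers $\phi$. For a large class of Weinstein domains $M$, Kartal \cite{Ka} detected $\phi$ in the wrapped Fukaya category of the complement of a fiber. He thereby obtained pairs of diffeomorphic but distinct Weinstein fillings of a contact manifold. His method descends from work of Seidel \cite{Se3} on the corresponding problem for closed manifolds: to distinguish symplectic forms on a closed simply connected manifold, where there is no flux, when their Gromov--Witten invariants also agree.

We solve this problem for some standard Calabi--Yau manifolds, starting in real dimension six. Two symplectic forms are called \emph{deformation equivalent} if they are joined by a path of symplectic forms.

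\begin{thm}\label{thm:six}
Let $X\subset(\CP^1)^4$ be a smooth hypersurface of multidegree $(2,2,2,2)$, and let $\omega$ be the restriction of the sum of the four Fubini--Study forms of area one. There are symplectic forms $\omega_k$ on $X$, $k\geq1$, such that:
\begin{enumerate}
\item each $\omega_k$ is cohomologous and deformation equivalent to $\omega$;
\item $(X,\omega_1),(X,\omega_3),(X,\omega_5),\dots$ are pairwise non-symplectomorphic;
\item no $\omega_k$ is K\"ahler for any complex structure, although each is a $C^\infty$-limit of K\"ahler forms.
\end{enumerate}
\end{thm}

In higher dimensions, the same construction changes the deformation type.

\begin{thm}\label{thm:high}
For every odd $n\geq5$ there is a simply connected projective Calabi--Yau manifold $(X,\omega)$ of complex dimension $n$, with $b_2(X)=1$, and an infinite set of symplectic forms on $X$ such that:
\begin{enumerate}
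\item each is cohomologous to $\omega$, is homotopic to $\omega$ through non-degenerate forms, and has the same primary Gromov--Witten invariants as $\omega$ in all genera;
\item none is deformation equivalent to the pull-back of another by a diffeomorphism.
\end{enumerate}
\end{thm}

Cohomologous, deformation equivalent forms that are not symplectomorphic were first found by McDuff \cite{Mc}, on an $8$-manifold with infinite fundamental group. Seidel's simply connected example \cite{Se3} is a pair of blow-ups of dimension $28$. Smith and Ward \cite{SW} recently found infinitely many cohomologous, deformation equivalent, non-isotopic forms on a simply connected $8$-manifold, but these forms are all symplectomorphic. The deformation inequivalent forms of Ruan \cite{Ru} and of Ionel and Parker \cite{IP1} are detected by Gromov--Witten invariants. Harris \cite{Ha} used squared Dehn twists to construct exotic Liouville $6$-manifolds whose difference disappears after a small deformation, and Theorem \ref{thm:six} exhibits similar behavior on a closed manifold. We know of no earlier example of two cohomologous, non-symplectomorphic forms with equal Gromov--Witten invariants on a simply connected Calabi--Yau manifold.

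Both theorems come from one construction. Throughout, $m\geq2$ is an \emph{even} integer and $T=\R^2/\Z^2$ has coordinates $z=(x,y)$.

\begin{assump}\label{assump}
$(X,\omega)$ is a closed connected symplectic manifold of dimension $2m+2$, with $c_1(X)=0$ in $H^2(X;\Z)$ and $H^1(X;\Z)=0$.
\end{assump}

The canonical bundle of $X$ then has a trivialization $\Omega_X$, unique up to homotopy.

\begin{defn}
A \textbf{torus of spheres} of area $A>0$ in $X$ is an embedding $\sigma:T\times S^m\to X$ with $\sigma^*\omega=A\,dx\wedge dy$.
\end{defn}

Its image $\Sigma$ is a spherically fibered coisotropic submanifold, as in Perutz \cite{Pe} and Wehrheim and Woodward \cite{WW}. A neighborhood of $\Sigma$ is a product $U=T\times D^*S^m$. Comparing $\Omega_X$ with the product trivialization on $U$ gives a class $\mu(\sigma)\in H^1(T;\Z)$. We call its divisibility the \textbf{index} of $\sigma$; the index is $0$ if $\mu(\sigma)=0$. After composing $\sigma$ with an element of $SL_2(\Z)$, we may assume that $\mu(\sigma)$ is a multiple of $dy$.

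Replacing $U$ by the mapping torus of $\tau^{2k}$, where $\tau$ is the Dehn twist of $D^*S^m$, gives a closed symplectic manifold $X_k$. This is a relative of the coisotropic Luttinger surgery of Baldridge and Kirk \cite{BK}. It leads to the following general result.

\begin{thm}\label{thm:general}
Suppose $(X,\omega)$ satisfies Assumption \ref{assump} and contains a torus of spheres. Then $X$ carries infinitely many pairwise non-symplectomorphic symplectic forms that are cohomologous to $\omega$, are homotopic to $\omega$ through non-degenerate forms, and have the same primary Gromov--Witten invariants as $\omega$. If $m=2$, they are deformation equivalent to $\omega$.
\end{thm}

The surgery changes the index of $\sigma$. A symplectomorphism need not preserve $\Sigma$, even up to isotopy, so we must compare the indices of two tori of spheres in arbitrary position. To $\sigma$ we associate the homology classes
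\[
\Sigma=\sigma_*[T\times S^m],\qquad a=\sigma_*[\gamma_x\times S^m],\qquad b=\sigma_*[\gamma_y\times S^m],\qquad S=\sigma_*[\mathrm{pt}\times S^m],
\]
where $\gamma_x,\gamma_y\subset T$ are the circles in the $x$- and $y$-directions. Those of $\sigma'$ are denoted by $\Sigma',a',b',S'$.

\begin{thm}\label{thm:rigid}
Suppose $X$ satisfies Assumption \ref{assump}. Let $\sigma,\sigma'$ be tori of spheres of equal area with $\mu(\sigma)=k\,dy$, $\mu(\sigma')=l\,dy$ and $k\neq0$. Put $d=\Sigma\cdot S'$. Then
\[
a\cdot a'=0,\qquad k\,(a\cdot b')=l\,d,\qquad l\,(a'\cdot b)=k\,d.
\]
In particular, $k$ divides $ld$, and $l$ divides $kd$.
\end{thm}

\begin{rk}
Holomorphic curves enter only through two published theories: the Lagrangian Floer theory of Fukaya, Oh, Ohta and Ono, recalled in Section \ref{subsec:reminder}, and Gromov--Witten theory with its symplectic sum formula, recalled in Appendix \ref{app}. Our method does not cover even complex dimensions. In real dimension six, a torus of spheres forces $b_2\geq2$, so the method does not apply to the quintic threefold.
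\end{rk}

\subsection{Summary of the proof of Theorem \ref*{thm:rigid}}
Translating $\gamma_x$ once around $T$ moves the Lagrangian $\sigma(\gamma_x\times S^m)$ in a loop with non-zero flux, and it comes back with its grading shifted by $\pm2k$. This is the dynamical feature of mapping tori used in \cite{Se3,Ka}. We play such shifts against the boundedness of graded Floer cohomology, an idea found in Seidel \cite{Se1} and Abouzaid \cite{Ab}. The difficulty is that the loop is not Hamiltonian, and that its members may bound holomorphic discs of Maslov index zero.

We regard $\sigma$ and $\sigma'$ as Lagrangian correspondences and pass to covers of the two tori of degree $N^2$. This gives two graded Lagrangians $L_0,L_1$ in the product of $X$ with a large four-torus. A symmetry argument shows that they are unobstructed for a common bulk deformation. In the large torus, a \emph{Hamiltonian} isotopy with bounded derivatives can carry most of $L_1$ through a number of periods comparable to $N$. This spreads the Floer generators over a range of degrees of size $N$, while the cohomology stays in bounded degrees. Averaging the resulting Morse inequality over translations and letting $N\to\infty$ gives two relations between intersection numbers. A fibered Dehn twist supplies a third.

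\subsection{Outline}
Section \ref{sec:structures} constructs $X_k$ and identifies it smoothly with $X$. Section \ref{sec:floer} defines $L_0,L_1$ and proves that they are unobstructed. Section \ref{sec:rigid} proves Theorem \ref{thm:rigid}, and Section \ref{sec:examples} deduces the other theorems. The Gromov--Witten invariants for $m\geq4$ are compared in Appendix \ref{app}.

\section{Structures on the twisted manifold}\label{sec:structures}

\subsection{Symplectic structure and grading}
Let $X$ satisfy Assumption \ref{assump}, and let $\sigma$ be a torus of spheres of area $A$. Put
\[
M=\{(u,p)\in\R^{m+1}\times\R^{m+1}:|u|=1,\ u\cdot p=0,\ |p|<4\delta\},\qquad \omega_M=\textstyle\sum du_i\wedge dp_i.
\]
By the coisotropic neighborhood theorem \cite{Go}, for small $\delta$ the map $\sigma$ extends to a symplectic embedding of $U=(T\times M,\,A\,dx\wedge dy+\omega_M)$.

The canonical bundle of $M$ has a trivialization that is unique up to homotopy. Let $\Omega_U$ be its product with the constant trivialization on $T$. We define $\mu(\sigma)\in H^1(U;\Z)=H^1(T;\Z)$ as the class of $\Omega_X/\Omega_U:U\to\C^*$. Equivalently, $2\mu(\sigma)$ is the Maslov class of the Lagrangian
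\begin{equation}\label{eq:graph}
\{(z,\sigma(z,u))\}\subset (T\times X,\,-A\,dx\wedge dy+\omega).
\end{equation}
Hence $\mu(\sigma)$ does not depend on the extension, and $\mu(\psi\circ\sigma)=\mu(\sigma)$ for every symplectomorphism $\psi$.

Choose a smooth function $r$ with $r(t)=t-\delta$ for $t\leq2\delta$ and $r(t)=0$ for $t\geq3\delta$. Let $\phi_t$ be the flow of $H=2\pi r(|p|)$ on $M\setminus S^m$, with the convention $\iota_{X_H}\omega_M=dH$. The map
\[
(u,p)\longmapsto w=|p|^{1/2}u+i|p|^{-1/2}p
\]
is a symplectic open embedding of $M\setminus S^m$ in the cone $\{\sum w_j^2=0\}\subset\C^{m+1}$. For $|p|\leq2\delta$ it takes $\phi_t$ to multiplication by $e^{-2\pi it}$. Thus $\tau=\phi_{1/2}$ extends over $S^m$ as the antipodal map. Up to inversion, $\tau$ is the Dehn twist. The map $1_T\times\tau$, extended by the identity, is a symplectomorphism $\tau_\sigma$ of $X$, and
\begin{equation}\label{eq:antipodal}
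\tau_\sigma(\sigma(z,u))=\sigma(z,-u).
\end{equation}

For $k\in\Z$, consider the mapping torus
\[
U_k=(\R/\Z\times\R\times M)\big/(x,y+1,\xi)\sim(x,y,\tau^{2k}\xi)
\]
with the form $A\,dx\wedge dy+\omega_M$. It agrees with $U$ where $|p|>3\delta$. Let $X_k$ be the result of replacing $U$ by $U_k$ in $X$. Since $\tau^{2k}$ is the identity near $S^m$, the zero sections form a torus of spheres $\sigma_k$ of area $A$ in $X_k$, with image $\Sigma_k$.

The map $(y,\xi)\mapsto\phi_{ky}(\xi)$ pulls $\omega_M$ back to $\omega_M+k\,dy\wedge dH$. Therefore
\begin{equation}\label{eq:Psi}
\Psi(x,y,\xi)=\big(x+kH(\xi)/A,\ y,\ \phi_{ky}(\xi)\big),
\end{equation}
extended by the identity, is a symplectomorphism $X_k\setminus\Sigma_k\to X\setminus\Sigma$.

\begin{lem}\label{lem:maslov}
$X_k$ satisfies Assumption \ref{assump}, and $\mu(\sigma_k)=\mu(\sigma)-(m-1)k\,dy$. A torus of spheres disjoint from $U$ has the same class $\mu$ in $X_k$ as in $X$.
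\end{lem}
\begin{proof}
The fundamental group of $M\setminus S^m$ is finite, so $H^1(U;\Z)\to H^1(U\setminus\Sigma;\Z)$ is an isomorphism. The same holds near $\Sigma_k$. It follows that removing $\Sigma$ or $\Sigma_k$ does not change $H^1$, and that $\Psi^*\Omega_X$ extends over $X_k$ after a homotopy. This proves the first and last assertions.

The derivative of $\Psi$ differs from $1\oplus D\phi_{ky}$ by a symplectic map that preserves the flag $\langle\partial_x\rangle\subset\langle\partial_x\rangle\oplus TM$ and acts trivially on its graded pieces. Such maps form a contractible group. The canonical bundle of the cone is trivialized by the residue of $dw_0\wedge\dots\wedge dw_m/\sum w_j^2$, which has weight $m-1$ under scaling. Hence, near $\Sigma_k$, the trivialization $\Psi^*\Omega_U$ is homotopic to $e^{-2\pi i(m-1)ky}\Omega_U$. As $\Psi$ acts trivially on $H^1(T;\Z)$, the formula follows.
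\end{proof}

\subsection{Deformation type in dimension six}
The next statement is a fibered version of the fragility of the squared Dehn twist in dimension four \cite[Section 1]{Se2}.

\begin{prop}\label{prop:fragile}
Let $m=2$. There are a closed two-form $\eta$ and a smooth path of symplectic forms $\omega_k^s$, $0\leq s\leq s_0$, on $X$ such that:
\begin{enumerate}
\item for $s>0$, $\omega_k^s$ is the pull-back of $\omega+s\eta$ by a diffeomorphism isotopic to the identity;
\item for $\omega_k:=\omega_k^0$, there is a symplectomorphism $(X,\omega_k)\to X_k$. It matches the classes $S$ of $\sigma$ and $\sigma_k$, and preserves the homology classes of cycles disjoint from $U$.
\end{enumerate}
In particular, $\omega_k$ is cohomologous and deformation equivalent to $\omega$.
\end{prop}
\begin{proof}
Let $\beta$ be the pull-back to $M$ of the round area form of $S^2$. The restrictions of $[\omega]$ and of the Poincar\'e dual of $\Sigma$ span $H^2(U;\R)$, because $S^2\subset M$ has non-zero self-intersection. So, after shrinking $\delta$, the form $\beta$ on $U$ extends to a closed form $\eta$ on $X$.

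The rotation action of $SO(3)$ on $(M,\omega_M+s\beta)$ has moment map $u\times p\pm su$, of norm $\sqrt{|p|^2+s^2}$. Where this norm is non-zero, its Hamiltonian flow is rotation about the axis given by the moment map, and is $2\pi$-periodic. Put $H^s=2\pi r(\sqrt{|p|^2+s^2})$. For $|s|<\delta$, the time $k$ map of $H^s$ is the identity where $|p|\leq\delta$ and where $|p|\geq3\delta$. These maps therefore depend smoothly on $s$, including at $s=0$, where we recover $\tau^{2k}$.

Gluing their mapping tori into $(X,\omega+s\eta)$ gives a smooth family of closed symplectic manifolds $X_k^s$, $0\leq s\leq s_0$, with $X_k^0=X_k$. For $s>0$ the function $H^s$ is smooth on all of $M$. So \eqref{eq:Psi}, with $H^s$ in place of $H$, defines a symplectomorphism $\Psi^s:X_k^s\to(X,\omega+s\eta)$ of the closed manifolds.

Trivialize the family by diffeomorphisms $h_s:X\to X_k^s$ with $h_{s_0}=(\Psi^{s_0})^{-1}$, and let $\omega_k^s$ be the pulled back forms. The maps $\Psi^s\circ h_s$ give (1), and $h_0$ gives the symplectomorphism in (2). The cycles mentioned in (2) exist in every $X_k^s$, so their classes can be computed at $s_0$, where the assertion follows from \eqref{eq:Psi}.
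\end{proof}

\subsection{Smooth structure in higher dimensions}

\begin{prop}\label{prop:smooth}
Let $m\geq4$. There is $N_0\geq1$ such that for each $k\in N_0\Z$ there is a diffeomorphism $h:X\to X_k$ with the following properties.
\begin{enumerate}
\item It is the identity outside $U$. On $U$ it is a bundle map over $T$, equal to the identity over $y=0$.
\item The pulled back symplectic form $\omega_k$ is cohomologous to $\omega$, and homotopic to $\omega$ through non-degenerate forms.
\end{enumerate}
\end{prop}
\begin{proof}
Since $m$ is even, $\tau$ has finite order in $\pi_0\mathrm{Diff}_c(M)$ \cite[Theorem 1.1]{KRW}. For $k$ divisible by this order, choose a compactly supported isotopy $\psi_y$ from $1_M$ to $\tau^{-2k}$, constant near $y=0,1$. Put $h(x,y,\xi)=(x,y,\psi_y(\xi))$ for $0\leq y\leq1$. Two-cycles can be moved off $U$, so $[\omega_k]=[\omega]$.

On $U$ we have $\omega_k=A\,dx\wedge dy+\psi_y^*\omega_M+dy\wedge\theta_y$ for some one-forms $\theta_y$ on $M$. The last term does not affect the top exterior power, so it can be scaled to zero. It remains to contract the loop $\psi_y^*\omega_M$ among non-degenerate forms that are standard at infinity.

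These forms are the sections of a bundle with fiber homotopy equivalent to $SO(2m)/U(m)$, over a relative complex with one $m$-cell and one $2m$-cell. The group $\pi_{m+1}(SO(2m)/U(m))=\pi_{m+2}(O)$ is finite. So is $\pi_{2m+1}(SO(2m)/U(m))$, because $\pi_{2m+1}(SO(2m))$ and $\pi_{2m}(U(m))$ are finite for $m$ even. Hence the space of sections has finite fundamental group (compare \cite[Section 5]{KRW}). Concatenating $j$ copies of the isotopy replaces $k$ by $jk$ and the loop by its $j$-th power. So we can choose $N_0$ such that the loop is contractible.
\end{proof}

\section{Bulk deformations and unobstructedness}\label{sec:floer}

\subsection{Reminder of Lagrangian Floer theory}\label{subsec:reminder}
Let $\Lambda$ be the Novikov field over $\Q$, with variable $q$, valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. Let $W$ be a closed symplectic manifold with trivialized canonical bundle. A \emph{brane} is a closed, connected, oriented, spin Lagrangian submanifold with a grading, that is, a real lift of its squared phase function \cite{Se1}. All discs with boundary on a brane have Maslov index zero, so the structures below are $\Z$-graded over $\Lambda_0$. We use the following results of \cite{FOOO}.

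\medskip\noindent
\textbf{(F1)} (\cite[Theorem 3.8.32]{FOOO}; see also \cite[Section 2]{FOOO2}.) For a brane $L$, there are multilinear operators $\fq_{i,j}$ of degree $2-2i-j$, with $i$ graded symmetric inputs in $H^*(W)$, with $j$ inputs in $H^*(L)$, and with values in $H^*(L;\Lambda_0)$. Modulo $\Lambda_+$, we have $\fq_{0,0}\equiv0$ and $\fq_{1,0}(\theta)\equiv\pm\theta|_L$. For each \emph{bulk class} $\fb\in H^2(W;\Lambda_+)$, the maps
\[
\fm_j^\fb=\sum_i\fq_{i,j}(\fb^{\otimes i};\,\cdot\,)
\]
form a filtered $A_\infty$-structure. For $\theta\in H^1(W;\Q)$, put $\fd^\theta_j=\sum_{i,i'}\fq_{i+i'+1,j}(\fb^{\otimes i}\otimes\theta\otimes\fb^{\otimes i'};\,\cdot\,)$. For $\fc\in H^1(L)$, define the formal power series
\[
\kappa(\fc)=\sum_j\fm_j^\fb(\fc,\dots,\fc)\in H^2(L),\qquad V_\theta(\fc)=\sum_j\fd_j^\theta(\fc,\dots,\fc)\in H^1(L).
\]
The part of the quadratic relation for $\fq$ that is linear in $\theta$ reads
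\begin{equation}\label{eq:cocycle}
\sum\fm^\fb(\fc,\dots,\fc,V_\theta(\fc),\fc,\dots,\fc)=\pm\sum\fd^\theta(\fc,\dots,\fc,\kappa(\fc),\fc,\dots,\fc).
\end{equation}

\medskip\noindent
\textbf{(F2)} (\cite[Theorems A and B, Sections 4.6 and 7.4]{FOOO}.) Let $g$ be a symplectomorphism of $W$ that preserves $\fb$ and preserves $L$ with its orientation and spin structure. Then $g$ induces a filtered $A_\infty$-automorphism $\ff$ of $(H^*(L;\Lambda_0),\fm^\fb)$, with $\ff_0\in H^1(L;\Lambda_+)$ and $\ff_1\equiv(g^{-1})^*$ modulo $\Lambda_+$. In particular, the homomorphism equation without inputs is
\begin{equation}\label{eq:natural}
\kappa(\ff_0)=\ff_1(\fm_0^\fb).
\end{equation}

\medskip\noindent
\textbf{(F3)} (\cite[Theorems B and G, Sections 3.7, 3.8 and 5.3]{FOOO}.) Let $L_0,L_1$ be transverse branes equipped with bounding cochains, that is, zeros of $\kappa$ in $H^1(L_i;\Lambda_+)$, for the same bulk class. There is a cochain complex over $\Lambda$ with basis $L_0\cap L_1$, graded by the index of graded intersection points. Its cohomology is unchanged when $L_1$, with its grading and bounding cochain, is moved by a Hamiltonian isotopy to another transverse position.

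\medskip
We also recall two elementary properties of the degree of an intersection point. It differs from the difference of the two gradings at that point by at most $\dim L_i$. Its parity is the local intersection sign, up to a sign independent of the point.

Symmetries are used to cancel obstructions in \cite{FOOO3}. We need the following variant, in which the symmetry is symplectic and may have infinite order.

\begin{lem}\label{lem:symmetry}
Suppose $H^1(W;\Q)\to H^1(L;\Q)$ is onto, and let $g$ be as in \textup{(F2)}. If $\fm_0^\fb\neq0$, its leading coefficient is a $g$-invariant element of $H^2(L;\Q)$.
\end{lem}
\begin{proof}
Choose classes $\theta_i\in H^1(W;\Q)$ restricting to a basis of $H^1(L;\Q)$, and let $t=(t_i)$ be the corresponding coordinates of $\fc$. The left side of \eqref{eq:cocycle} is the derivative of $\kappa$ along the formal vector field $V_\theta$. The right side is a matrix over $\Lambda_0[[t]]$ applied to $\kappa$. Since $V_{\theta_i}(0)\equiv\pm\theta_i|_L$ modulo $\Lambda_+$, the fields $V_{\theta_i}$ form a basis of the vector fields over the local ring $\Lambda_0[[t]]$. Hence
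\[
\partial\kappa/\partial t_i=R_i\,\kappa
\]
for some matrices $R_i$ over $\Lambda_0[[t]]$.

Write $\kappa(0)=\fm_0^\fb\equiv q^Eo$ modulo $q^E\Lambda_+$, with $0\neq o\in H^2(L;\Q)$. By induction on the degree in $t$, all Taylor coefficients of $\kappa$ are divisible by $q^E$. As $\ff_0$ has coefficients in $\Lambda_+$, we get $\kappa(\ff_0)\equiv q^Eo$ modulo $q^E\Lambda_+$. Now \eqref{eq:natural} gives $o=(g^{-1})^*o$.
\end{proof}

\subsection{Two Lagrangians in a finite cover}\label{subsec:two}
Let $\sigma,\sigma'$ be as in Theorem \ref{thm:rigid}, and rescale $\omega$ so that their area is one. For $N\geq1$, let $T_N=\R^2/N\Z^2$ and
\[
W=\big(T_N\times T_N\times X,\ -dx\wedge dy-dx'\wedge dy'+\omega\big),
\]
with coordinates $z=(x,y)$ and $z'=(x',y')$ on the two tori. For $v=(v_1,v_2)\in T\times T$, define
\[
L_0=\{(z,z',\sigma(z+v_1,u)):y'=0\},\qquad L_1=\{(z,z',\sigma'(z'+v_2,u')):y=0\}.
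\]
Both are embedded Lagrangians diffeomorphic to $(S^1)^3\times S^m$. We give them the spin structures determined by the translation invariant framing of $(S^1)^3$.

Let $\Omega_0$ be the product of $\Omega_X$ with the constant trivializations on the tori. We trivialize the canonical bundle of $W$ by
\begin{equation}\label{eq:Omega}
\Omega=e^{-2\pi i(ky+ly')}\,\Omega_0.
\end{equation}
By \eqref{eq:graph}, the squared $\Omega_0$-phase of $L_0$ is a constant times $\exp2\pi i\big(2ky+\vartheta(z+v_1,u)\big)$, for a fixed real function $\vartheta$ on $T\times S^m$. The same holds for $L_1$, with $2ly'$ in place of $2ky$. So $L_0$ and $L_1$ have gradings with respect to $\Omega$ that are \emph{bounded independently of $N$ and $v$}. We fix such gradings.

\begin{prop}\label{prop:unobstructed}
For all $N$ and $v$, there is a bulk class for which $0$ is a bounding cochain on both $L_0$ and $L_1$.
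\end{prop}
\begin{proof}
Take $\fb=s[dx\wedge dy]+s'[dx'\wedge dy']$. The group $H^2(L_0;\Q)$ has the basis $dx\wedge dy$, $dx\wedge dx'$, $dy\wedge dx'$, together with the generator of $H^2(S^2)$ if $m=2$. There is a similar basis for $L_1$. Let $\kappa_0(s,s')$ be the coefficient of $dx\wedge dy$ in $\fm_0^\fb(L_0)$, and let $\kappa_1(s,s')$ be that of $dx'\wedge dy'$ in $\fm_0^\fb(L_1)$.

By (F1), these are power series over $\Lambda_0$ with constant terms in $\Lambda_+$. Modulo $\Lambda_+$, their linear terms are $\pm s$ and $\pm s'$ respectively. By Hensel's lemma they have a common zero in $\Lambda_+^2$. Let $\fb$ be the corresponding class.

Consider the symplectomorphism $g=1\times(-1)\times\tau_\sigma$ of $W$. It preserves $\fb$, and by \eqref{eq:antipodal} it acts on $L_0$ by
\[
(x,y,x',u)\longmapsto(x,y,-x',-u).
\]
This preserves the orientation, since $m$ is even. It preserves the spin structure, since along $(S^1)^3\times\{u\}$ it takes constant framings to constant framings. It fixes $dx\wedge dy$ and negates all the other basis elements of $H^2(L_0;\Q)$.

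If $\fm_0^\fb(L_0)$ were non-zero, Lemma \ref{lem:symmetry} would make its leading coefficient a non-zero multiple of $dx\wedge dy$. This contradicts $\kappa_0=0$. For $L_1$, use $(-1)\times1\times\tau_{\sigma'}$ in the same way.
\end{proof}

\section{The rigidity theorem}\label{sec:rigid}

We keep the setting of Section \ref{subsec:two}. Computing $\int_X\omega\cup PD(\Sigma)\cup PD(\Sigma')$ by restriction to $\Sigma$ and to $\Sigma'$ shows that
\begin{equation}\label{eq:symmetric}
\Sigma'\cdot S=\Sigma\cdot S'=d.
\end{equation}
If $e=\pm2$ denotes the self-intersection number of $S^m$ in $M$, then
\begin{equation}\label{eq:self}
\Sigma\cdot S=a\cdot b=e,
\end{equation}
and likewise for $\sigma'$.

\subsection{Generators and their degrees}
After a Hamiltonian perturbation of $\sigma'$, we may assume that $\sigma$ and $\sigma'$ are transverse. Then
\[
Z=\{(z,z',u,u'):\sigma(z,u)=\sigma'(z',u')\}\subset T\times T\times S^m\times S^m
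\]
is a closed oriented surface. Let $j:Z\to T\times T$ be the projection.

Fix a smooth $\Z^2$-periodic function $f(x,x')$. On $B_N=(\R/N\Z)^2$, put
\[
F(x,x')=N^2f(x/N,x'/N),\qquad \nu=kF_x+lF_{x'}.
\]
From now on, constants in $O(\cdot)$ may depend on $\sigma,\sigma'$ and $f$, but not on $N$ or $v$. Thus the second derivatives of $F$ are $O(1)$, and $\nu=O(N)$. Consider the Hamiltonian isotopy $\chi_t$ of $W$ that is the identity on $X$ and acts on the tori by
\[
\chi_t(x,y,x',y')=(x,\ y+tF_x,\ x',\ y'+tF_{x'}).
\]
Define $\lambda:B_N\to T\times T$ and $\Phi:B_N\times Z\to T\times T$ by
\[
\lambda(x,x')=(x,F_x,x',-F_{x'})\bmod\Z^4,\qquad \Phi(w,\rho)=j(\rho)-\lambda(w).
\]

\begin{lem}\label{lem:generators}
Let $v$ be a regular value of $\Phi$. Then $L_0$ is transverse to $\chi_1(L_1)$, and their intersection points correspond bijectively to the points $(w,\rho)\in\Phi^{-1}(v)$. Moreover,
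\begin{equation}\label{eq:degree}
\deg(w,\rho)=\pm2\nu(w)+O(1),
\end{equation}
and $(-1)^{\deg(w,\rho)}$ is the sign of $\det D\Phi$ at $(w,\rho)$, up to a sign independent of the point.
\end{lem}
\begin{proof}
A point of $\chi_1(L_1)$ has the form
\[
\big(x,\ F_x,\ x',\ y'+F_{x'},\ \sigma'((x',y')+v_2,u')\big).
\]
Equating its torus coordinates with those of a point of $L_0$ is a transverse condition. It determines $y=F_x$ and $y'=-F_{x'}$, and leaves $w=(x,x')$, $u$ and $u'$ free. Equating the $X$-coordinates then says that $(\lambda(w)+v,u,u')$ is a point $\rho$ of $Z$, that is, $\Phi(w,\rho)=v$. The same elimination on tangent spaces proves the assertions about transversality and signs.

Along a trajectory of $\chi_t$, $0\leq t\leq1$, the lifted function $ky+ly'$ increases by $\nu$. The derivative of $\chi_t$ is the identity on $TX$, and on the tori it is the shear by $t\,D^2F$, where $D^2F=O(1)$. So the lifted $\Omega_0$-phase of any Lagrangian subspace changes by $O(1)$. By \eqref{eq:Omega}, the grading of $\chi_1(L_1)$ is $-2\nu+O(1)$. The grading of $L_0$ is $O(1)$, and \eqref{eq:degree} follows.
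\end{proof}

\subsection{The averaged Morse inequality}

\begin{lem}\label{lem:morse}
For almost every $v\in T\times T$,
\begin{equation}\label{eq:morse}
\Big|\sum_{(w,\rho)\in\Phi^{-1}(v)}\operatorname{sign}(\det D\Phi)\;\nu(w)^2\Big|\leq O(N)\cdot\#\Phi^{-1}(v).
\end{equation}
\end{lem}
\begin{proof}
Let $v$ be a regular value both of $\Phi$ and of the corresponding map for $f=0$. By Proposition \ref{prop:unobstructed} and (F3), the Floer complexes of $(L_0,L_1)$ and $(L_0,\chi_1(L_1))$ are defined and have the same cohomology. By \eqref{eq:degree} with $f=0$, this cohomology lies in degrees $O(1)$.

The second complex $C^*$ lies in degrees $O(N)$. It is the direct sum of its cohomology and of acyclic complexes $\Lambda\to\Lambda$ in consecutive degrees $i,i+1$. To the sum $\sum_i(-1)^ii^2\dim C^i$, a basis element of the cohomology contributes $O(1)$, and an acyclic summand contributes $\pm(2i+1)=O(N)$. Hence
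\[
\Big|\sum_{(w,\rho)}(-1)^{\deg(w,\rho)}\deg(w,\rho)^2\Big|\leq O(N)\cdot\#\Phi^{-1}(v).
\]
Finally, $\deg(w,\rho)^2=4\nu(w)^2+O(N)$ by \eqref{eq:degree}.
\end{proof}

\begin{prop}\label{prop:relations}
Under the assumptions of Theorem \ref{thm:rigid},
\begin{equation}\label{eq:relations}
a\cdot a'=0\qquad\text{and}\qquad k^2\,(a\cdot b')+l^2\,(a'\cdot b)=2kl\,d.
\end{equation}
\end{prop}
\begin{proof}
We integrate \eqref{eq:morse} against the volume form $dv$ of $T\times T$. The derivative of $\Phi$ is $O(1)$, so
\[
\int\#\Phi^{-1}(v)\,dv=\int_{B_N\times Z}|\Phi^*dv|=O(N^2).
\]
The change of variables formula therefore gives
\begin{equation}\label{eq:cubic}
\int_{B_N\times Z}\nu^2\,\Phi^*dv=O(N^3).
\end{equation}

Pull $dv$ back by the map $(T\times T)\times Z\to T\times T$, $(t,\rho)\mapsto j(\rho)-t$, and integrate over $Z$. The result is a translation invariant two-form $\zeta$ on $T\times T$, and the left side of \eqref{eq:cubic} equals $\int_{B_N}\nu^2\lambda^*\zeta$.

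Up to one overall sign, the period of $\zeta$ on a two-cycle $C$ is $j_*[Z]\cdot C$. This is the intersection number of $(\sigma\times\sigma')_*[C\times S^m\times S^m]$ with the diagonal $\Delta\subset X\times X$. For cycles of complementary dimension in $X$, we have $(P\times P')\cdot\Delta=(-1)^{\dim P'}P\cdot P'$. Evaluating on the six coordinate tori and using \eqref{eq:symmetric}, we find, up to the overall sign,
\begin{align*}
\zeta={}&d\,(dx\wedge dy+dx'\wedge dy')-(a\cdot a')\,dx\wedge dx'-(a\cdot b')\,dx\wedge dy'\\
&-(a'\cdot b)\,dx'\wedge dy-(b\cdot b')\,dy\wedge dy'.
\end{align*}
Substituting $y=F_x$ and $y'=-F_{x'}$ gives
\[
\lambda^*\zeta=\big(-(a\cdot a')+QF+(b\cdot b')\det D^2F\big)\,dx\wedge dx',
\]
where
\[
Q=(a'\cdot b)\,\partial_x^2+2d\,\partial_x\partial_{x'}+(a\cdot b')\,\partial_{x'}^2.
\]
After rescaling, the left side of \eqref{eq:cubic} is exactly $\pm N^4$ times
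\begin{equation}\label{eq:integral}
\int_{\R^2/\Z^2}(kf_x+lf_{x'})^2\,\big(-(a\cdot a')+Qf+(b\cdot b')\det D^2f\big)\,dx\,dx'.
\end{equation}
Letting $N\to\infty$, we see that \eqref{eq:integral} vanishes for every $f$.

Its three terms are homogeneous in $f$ of degrees $2$, $3$ and $4$, so each vanishes separately. Since $k\neq0$, the first term gives $a\cdot a'=0$. For the second, choose linear coordinates $(s,t)$ with $\partial_s=k\partial_x+l\partial_{x'}$ and $t=lx-kx'$. Then $Q=q_0\partial_s^2+q_1\partial_s\partial_t+q_2\partial_t^2$, with
\[
q_2=l^2(a'\cdot b)-2kl\,d+k^2(a\cdot b').
\]
Take $f=\alpha(s)\beta(t)$ in a small disc and zero elsewhere, where $\alpha,\beta$ are non-zero, non-negative bump functions. The functions $f_s^2f_{ss}$ and $f_s^2f_{st}$ are derivatives of $f_s^3/3$ and integrate to zero. On the other hand,
\[
\int f_s^2f_{tt}\,ds\,dt=-2\int\alpha\dot\alpha^2\,ds\int\beta\dot\beta^2\,dt\neq0.
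\]
Hence $q_2=0$.
\end{proof}

\subsection{Proof of Theorem \ref*{thm:rigid}}
We apply Proposition \ref{prop:relations} a second time, to $\sigma$ and $\sigma''=\tau_{\sigma'}\circ\sigma$. Both have $\mu=k\,dy$, so
\begin{equation}\label{eq:second}
a\cdot b''+a''\cdot b=2\,\Sigma''\cdot S.
\end{equation}

The map $\tau_{\sigma'}$ is supported in a tubular neighborhood of $\Sigma'$. Therefore $\Sigma''-\Sigma$ is a multiple of $\Sigma'$, and $a''-a$ is a combination of $a'$ and $b'$. Moreover, $\tau_{\sigma'}$ preserves intersection numbers and negates $S'$, $a'$ and $b'$. Thus
\[
\Sigma''\cdot S'=-d,\qquad a''\cdot a'=-a\cdot a'=0,\qquad a''\cdot b'=-a\cdot b'.
\]
By \eqref{eq:self}, this determines the coefficients:
\[
\Sigma''=\Sigma-\tfrac2e\,d\,\Sigma',\qquad a''=a-\tfrac2e\,(a\cdot b')\,a'.
\]
The same computation applies to $\tau_{\sigma'}^{-1}$, so $a\cdot b''=(\tau_{\sigma'}^{-1})_*a\cdot b=a''\cdot b$. Substituting in \eqref{eq:second} gives
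\begin{equation}\label{eq:det}
(a\cdot b')(a'\cdot b)=d^2.
\end{equation}

By \eqref{eq:relations} and \eqref{eq:det}, the numbers $k^2(a\cdot b')$ and $l^2(a'\cdot b)$ have sum $2kld$ and product $(kld)^2$. So both equal $kld$. This proves the theorem if $l\neq0$. If $l=0$, it gives $a\cdot b'=0$, and then $d=0$ by \eqref{eq:det}, as required. \qed

\section{Examples and applications}\label{sec:examples}

\subsection{Two general consequences}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $N_0$ be as in Proposition \ref{prop:smooth} if $m\geq4$, and let $N_0=1$ if $m=2$. By Propositions \ref{prop:fragile}, \ref{prop:smooth} and \ref{prop:GW}, it suffices to show that the manifolds $X_k$, $k\in N_0\Z$, have infinitely many symplectomorphism types.

Arrange that $\mu(\sigma)$ is a multiple of $dy$, and choose an odd prime $p$ not dividing $(m-1)N_0$. By Lemma \ref{lem:maslov}, for every $i\geq0$ there is $k_i\in N_0\Z$ such that the index of $\sigma_{k_i}$ has $p$-adic valuation exactly $i$.

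Suppose that $r$ of the manifolds $X_{k_i}$ are symplectomorphic. Then one of them contains $r$ tori of spheres of equal area whose indices $n_1,\dots,n_r$ have strictly increasing valuations. Their matrix $d_{ij}=\Sigma_i\cdot S_j$ is symmetric by \eqref{eq:symmetric}. By Theorem \ref{thm:rigid}, $n_j$ divides $n_id_{ij}$, so $p$ divides $d_{ij}$ for $i<j$. The diagonal entries are $\pm2$, so the matrix is invertible modulo $p$. Hence the classes $S_j$ are linearly independent, and $r\leq b_m(X)$.
\end{proof}

\begin{prop}\label{prop:nonkahler}
Let $(X,\omega)$ be a closed simply connected symplectic $6$-manifold with $c_1=0$, with $[\omega]$ integral and with $b_3>4$. If $X$ contains a torus of spheres of non-zero index, then $\omega$ is not K\"ahler for any complex structure.
\end{prop}
\begin{proof}
Let $\mu(\sigma)=k\,dy$ with $k\neq0$. Let $I\subset H_3(X;\R)$ be the span of the classes $\psi_*a$, for all symplectomorphisms $\psi$. It is non-zero by \eqref{eq:self}, and isotropic by Theorem \ref{thm:rigid}. So the symplectomorphism group acts reducibly on $H^3(X;\R)$. We show that this action is irreducible if $\omega$ is K\"ahler.

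In that case $X$ is projective, $K_X$ is holomorphically trivial, and $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. Embed $X$ by a high power of a line bundle with Chern class $[\omega]$. By the Bogomolov--Tian--Todorov theorem, the Hilbert scheme is smooth at $[X]$, and its Kodaira--Spencer map is onto. Consider the universal family over a smooth connected Zariski neighborhood of $[X]$ over which all fibers are smooth. By Moser's theorem, its monodromy is realized by symplectomorphisms of $(X,\omega)$.

We use Deligne's theorem \cite[Proposition 1.13]{De}. Over a smooth quasi-projective base, a polarizable complex variation of Hodge structure is a direct sum of variations with irreducible local systems. Moreover, an irreducible local system carries at most one such variation, up to a shift of the bigrading.

Decompose $H^3(X;\C)$ in this way. Let $V_1$ be the summand containing the line $H^{3,0}$, and $V_2$ the one containing $H^{0,3}$. The cup product maps
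\[
H^1(TX)\otimes H^{3,0}\to H^{2,1},\qquad H^{1,2}\to\operatorname{Hom}(H^1(TX),H^{0,3})
\]
are isomorphisms, so $H^{2,1}\subset V_1$ and $H^{1,2}\subset V_2$. If $V_1=V_2$, the monodromy is irreducible. Otherwise, the Hodge numbers of $V_1$ and $V_2$ are $(1,h^{2,1})$ and $(h^{2,1},1)$, with $h^{2,1}>1$. So they are non-isomorphic local systems, and they are the only proper non-zero invariant subspaces. Neither is real, so the monodromy on $H^3(X;\R)$ is again irreducible.
\end{proof}

To find tori of spheres in projective manifolds, we use degenerate equations.

\begin{lem}\label{lem:persist}
Let $s_0$ be a holomorphic section of a vector bundle over a compact K\"ahler manifold $(Y,\omega)$. Let $C\subset s_0^{-1}(0)$ be a compact submanifold along which $s_0$ vanishes transversely. For every holomorphic section $s$ close to $s_0$, there is an embedding $C\to s^{-1}(0)$ that is close to the inclusion and pulls $\omega$ back to $\omega|_C$.
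\end{lem}
\begin{proof}
Near $C$, the zero sets of $s_0+t(s-s_0)$, $0\leq t\leq1$, form a smooth family of complex, hence symplectic, submanifolds. The kernel of $\omega$ on the total space of this family defines a symplectic parallel transport. Its speed in $Y$ tends to zero with $s-s_0$, so on $C$ it is defined up to $t=1$.
\end{proof}

\subsection{Proof of Theorem \ref*{thm:six}}
All smooth hypersurfaces of the given multidegree are symplectomorphic by Moser's theorem, so we may choose the equation. By adjunction and the Lefschetz theorem, $X$ is simply connected, $c_1=0$, and $H^2(X;\Z)$ has a basis $H_1,\dots,H_4$ pulled back from the factors. We have $H_i^2=0$, the product of three distinct $H_i$ is $2$, and $[\omega]=\sum H_i$. The Euler characteristic is $-128$, so $b_3=138$.

The Lagrangian sphere $R=\{(w,-1/\bar w)\}\subset\CP^1\times\CP^1$ misses the diagonal. Hence it misses a smooth curve $E=\{g=0\}$ of bidegree $(2,2)$ close to twice the diagonal. This curve is a torus of area $4$. The section $g(w_1,w_2)g(w_3,w_4)$ vanishes transversely along the disjoint submanifolds $R\times E$ and $E\times R$. By Lemma \ref{lem:persist}, a nearby smooth hypersurface $X$ contains disjoint tori of spheres $\sigma$ and $\sigma^\circ$ of area $4$. Their spheres satisfy
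\begin{equation}\label{eq:spheres}
\big(\textstyle\sum c_iH_i\big)\cdot S=\pm(c_1-c_2),\qquad \big(\textstyle\sum c_iH_i\big)\cdot S^\circ=\pm(c_3-c_4).
\end{equation}
Both have index zero by Proposition \ref{prop:nonkahler}.

Form $X_k$ using a neighborhood of $\sigma$ that misses $\sigma^\circ$, and let $\omega_k$ be given by Proposition \ref{prop:fragile}. This proves (1). By Lemma \ref{lem:maslov}, $(X,\omega_k)$ contains a torus of spheres $\sigma_k$ of index $k$ with sphere class $S$, and the torus of spheres $\sigma^\circ$ of index $0$.

By Proposition \ref{prop:nonkahler}, $\omega_k$ is not K\"ahler. Since $h^{2,0}(X)=0$, the form $\eta$ of Proposition \ref{prop:fragile} is cohomologous to a $(1,1)$-form $\eta'$. For small $s>0$, Moser's theorem makes $\omega_k^s$ isotopic to the K\"ahler form $\omega+s\eta'$. This proves (3).

Suppose now that $(X,\omega_k)\cong(X,\omega_l)$ with $k,l\geq1$. Then $(X,\omega_k)$ also contains a torus of spheres $\sigma'$ of area $4$ and index $l$. Write $PD(\Sigma')=\sum c_iH_i$. Restriction to $\Sigma'$ gives
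\[
\int_X\omega^2\,PD(\Sigma')=0,\qquad\int_X\omega\,PD(\Sigma')^2=4\,\Sigma'\cdot S'=-8.
\]
The first equation says that $\sum c_i=0$, and the second then says that $\sum c_i^2=2$. Theorem \ref{thm:rigid}, applied to $\sigma'$ and $\sigma^\circ$, gives $\Sigma'\cdot S^\circ=0$. So $c_3=c_4$ by \eqref{eq:spheres}. It follows that $PD(\Sigma')=\pm(H_1-H_2)$ and $\Sigma'\cdot S=\pm2$.

Applying Theorem \ref{thm:rigid} to $\sigma'$ and $\sigma_k$, we find that $k$ divides $2l$ and $l$ divides $2k$. If both are odd, then $k=l$. This proves (2). \qed

\begin{rk}
Vanishing cycles span $H_3(X;\Q)$ for the form $\omega$. In contrast, for $k\geq1$ every Lagrangian sphere $K\subset(X,\omega_k)$ is orthogonal to the non-zero class $a$ of $\sigma_k$. Indeed, Theorem \ref{thm:rigid} and the Picard--Lefschetz formula give $0=a\cdot(\tau_K)_*a=\pm(a\cdot K)^2$.
\end{rk}

\subsection{Proof of Theorem \ref*{thm:high}}
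Put $m=n-1\geq4$. Equip $\C\oplus\C^{m+3}$ with the quadratic form $-w_0^2+w\cdot w$, and let $Y$ be the Grassmannian of isotropic two-planes. It is a rational homogeneous variety of dimension $2m+1$, with $b_2=1$ and $K_Y=\mathcal O(-m-1)$ in the Pl\"ucker embedding. Let $\omega$ be the Fubini--Study form.

Let $X\subset Y$ be a transverse intersection with $m-1$ hyperplanes and one quadric. By adjunction and the Lefschetz theorem, $X$ is a simply connected Calabi--Yau manifold of dimension $m+1=n$ with $b_2=1$. We claim that it contains a torus of spheres.

Let $Y^\circ\subset Y$ be the set of planes not contained in $\C^{m+3}$. Intersecting with $\C^{m+3}$ defines a map
\[
\pi:Y^\circ\to\{w\cdot w=0\}\subset\CP^{m+2}.
\]
It is a submersion, being equivariant for $SO(m+3,\C)$. It is given by contraction with $dw_0$, so it is linear in the Pl\"ucker coordinates. Cut the target transversely by $m-1$ hyperplanes and one quadric. The result is an elliptic curve $E$ of degree four. The equations pull back to a section of $\mathcal O(1)^{\oplus(m-1)}\oplus\mathcal O(2)$ on $Y$ that vanishes transversely along $\pi^{-1}(E)$. Consider
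\[
C=\big\{\langle(1,u),(0,w)\rangle:[w]\in E,\ u\in\R^{m+3},\ |u|=1,\ u\cdot w=0\big\}\subset\pi^{-1}(E).
\]
The vectors $(1,u)$ and $(0,w)$ are Hermitian orthogonal, so the plane determines $[w]$ and $u$. Thus $C$ is the sphere bundle of a real vector bundle of rank $m+1$ over $E$, complementary to the underlying real bundle of $\mathcal O_E(-1)$. This bundle is orientable, and $w_2=0$ because $\deg E$ is even. So it is trivial, and $C\cong E\times S^m$.

Locally on $C$, put $e_1=(1,u)/\sqrt2$ and $e_2=(0,w)/|w|$. The Fubini--Study form is a constant times
\[
d\langle e_1\wedge e_2,\,d(e_1\wedge e_2)\rangle=d\langle e_1,de_1\rangle+d\langle e_2,de_2\rangle.
\]
The first term vanishes, since $e_1$ is a real unit vector. So $\omega|_C$ is the pull-back of the Fubini--Study form of $E$. The claim follows from Lemma \ref{lem:persist} and Moser's theorem.

Theorem \ref{thm:general} now gives infinitely many pairwise non-symplectomorphic forms satisfying (1). Suppose one of them is joined to a pull-back of another by a path of symplectic forms. The two ends have the same volume, so we can rescale the path to have constant volume without changing its ends. Since $b_2=1$, its cohomology class is then constant. By Moser's theorem the two forms are symplectomorphic, a contradiction. \qed

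\appendix
\section{Comparison of Gromov--Witten invariants using the sum formula}\label{app}

We use the following consequence of the symplectic sum formula of Li and Ruan \cite[Section 5]{LR}; see also \cite{IP2}. Let $P$ be a separating hypersurface in a closed symplectic manifold $X'$. Suppose $P$ is a level set of a Hamiltonian that generates a free circle action near $P$. Symplectic cutting gives two manifolds $Y_1,Y_2$ with common divisor $D=P/S^1$, and a collapsing map $c:X'\to Y=Y_1\cup_DY_2$. Then, for $B\in H_2(Y;\Z)$ and $\alpha_i\in H^*(Y;\Q)$, the number
\begin{equation}\label{eq:sum}
\sum_{c_*\beta=B}GW^{X'}_{g,\beta}(c^*\alpha_1,\dots,c^*\alpha_r)
\end{equation}
is given by a universal expression in the relative invariants of $(Y_1,D)$ and $(Y_2,D)$. In particular, it depends on $X'$ only through these two pairs.

\begin{prop}\label{prop:GW}
For $m\geq4$ and $k\in N_0\Z$, the forms $\omega$ and $\omega_k$ of Proposition \ref{prop:smooth} have the same primary Gromov--Witten invariants.
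\end{prop}
\begin{proof}
Cut $X$ and $X_k$ along $P=T\times\{|p|=\delta\}$, using the circle action $\phi_t$. The inner pieces are equal, and $\Psi$ identifies the outer pieces. By \eqref{eq:Psi}, $\Psi$ commutes with the circle action. It induces the identity on $D$, because $H=0$ on $P$. So we get collapsing maps $c:X\to Y$ and $c_k:X_k\to Y$ to the same space. Put $c'=c_k\circ h$. By \eqref{eq:sum}, it suffices to check the following three statements.

\emph{The maps $c_*$ and $c'_*$ on $H_2(X;\Z)$ are equal and injective.} They are equal because $c=c'$ outside $U$, and two-cycles can be moved off $U$. Up to homotopy, $Y$ is the union of $X$ and the mapping cylinder of $P\to D$. By the Mayer--Vietoris sequence, $\ker c_*$ is the image of $\ker(H_2(P)\to H_2(D))$. The unit cotangent bundle of $S^m$ is $2$-connected, so $H_2(P)=H_2(T)$, which injects into $H_2(D)$.

\emph{The map $c^*$ is onto in rational cohomology.} By the Mayer--Vietoris sequence, we must show that the restriction to $P$ of any class on $X$ is pulled back from $D$. The restriction factors through $H^*(U)=H^*(T)\otimes H^*(S^m)$. The generator of $H^m(S^m;\Q)$ is a multiple of the Euler class, so it vanishes on the unit cotangent bundle. The remaining classes come from $T$, hence from $D$.

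\emph{The maps $c^*$ and $c'^*$ agree in rational cohomology.} Let $\alpha\in H^j(Y;\Q)$ and $\gamma=c'^*\alpha-c^*\alpha$. This class vanishes outside $U$, so it comes from $H^*_c(U)=H^*(T)\otimes H_c^*(M)$.

If $j<2m$, then $\gamma$ is the image of the product of some $\gamma_0\in H^*(T)$ with the Thom class of $M$. Since the Euler number is non-zero, $\gamma_0$ is determined by $\sigma^*\gamma$. Now $H^*(U_k)\cong H^*(T\times S^m)$ is generated by $H^*(T)$ and by one class of degree $m$, which is detected on a single fiber. So $h\circ\sigma$ and $\sigma_k$ induce the same map on $H^*(U_k)$, by Proposition \ref{prop:smooth}(1). As $c_k\circ\sigma_k=c\circ\sigma$, we get $\sigma^*\gamma=0$, and hence $\gamma=0$.

If $j\geq2m$, let $\alpha'\in H^{2m+2-j}(Y;\Q)$. By the previous case $c^*\alpha'=c'^*\alpha'$. Both $c$ and $c'$ send $[X]$ to $[Y_1]+[Y_2]$, so $\int_X\gamma\cup c^*\alpha'=0$. Since $c^*$ is onto, Poincar\'e duality gives $\gamma=0$.
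\end{proof}

\end{document}
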